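\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Formation of hairy black holes]{Formation of hairy black holes from unstable Reissner--Nordstr\"om--anti-de Sitter black holes in spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\QQ}{\mathsf{Q}}

\begin{document}

\begin{abstract}
We consider spherically symmetric, asymptotically anti-de Sitter solutions of the Einstein--Maxwell--Klein--Gordon system, with conformal mass, any scalar charge, and Dirichlet boundary conditions. We prove that if the data contain a trapped sphere, and have less mass than the extremal black hole of that radius, then the solution is global and converges to a single stationary black hole. No smallness is assumed. When the Reissner--Nordstr\"om--anti-de Sitter black hole with the same mass and charge is linearly unstable, the limit has scalar hair for an open and dense set of data. This determines the end state of the charged superradiant instability in this model. The radius of the apparent horizon serves as a Lyapunov function, and a red-shift inequality valid for large data controls the derivatives of the field.
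\end{abstract}

\maketitle

\section{Introduction}

We study the Einstein--Maxwell--Klein--Gordon system in four spacetime dimensions, with cosmological constant $-3$:
\begin{equation}\label{EMKG}
\begin{gathered}
R_{ab}-\tfrac12Rg_{ab}-3g_{ab}=2\mathbb{T}_{ab},\\
\nabla_aF^{ab}=-q\Im(\bar\psi D^b\psi),\qquad D^aD_a\psi=-2\psi.
\end{gathered}
\end{equation}
Here $F=d\mathbf{A}$, $D=\nabla-iq\mathbf{A}$, the charge $q\in\mathbb{R}$ is arbitrary, and
\[
\mathbb{T}_{ab}=\Re(D_a\psi\overline{D_b\psi})+F_{ac}F_b{}^{c}
-\tfrac12g_{ab}\left(D^c\psi\overline{D_c\psi}-2|\psi|^2+\tfrac12F_{cd}F^{cd}\right).
\]
We assume spherical symmetry and impose the Dirichlet condition $r\psi\to0$ at infinity, where $r$ is the area radius. The black holes with $\psi=0$ form the Reissner--Nordstr\"om--anti-de Sitter (RN-AdS) family. We will prove that generic perturbations of a linearly unstable member of this family settle down to a stationary black hole with $\psi\neq0$, that is, to a black hole with hair.

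A wave can extract energy from a rotating or charged black hole, and if it is reflected back it can grow exponentially \cite{PT}. In anti-de Sitter space the reflection is provided by infinity. The instability of RN-AdS to scalar fields \cite{Gubser} is the basis of the theory of holographic superconductors \cite{HHH}, and its end state has long been expected to be a hairy black hole. This expectation rests on perturbative and numerical constructions of stationary solutions \cite{Basu}, \cite{DM}, \cite{MFK}, and on numerical evolutions. These were carried out for planar horizons in \cite{MKT}, for spherical horizons and a massless field by Bosch, Green, and Lehner \cite{BGL}, and for a black hole in a cavity in \cite{SG}.

Rigorous work has treated either the stable regime or special solutions. Holzegel and Smulevici \cite{HS} proved that Schwarzschild-AdS is asymptotically stable under small spherically symmetric perturbations, with no Maxwell field. Growing modes were constructed on Kerr in \cite{SR} and on Kerr-AdS in \cite{Dold}, and hairy black holes bifurcating from Kerr were constructed in \cite{CSR}. The results closest to ours are those of Zheng, who constructed growing modes on RN-AdS \cite{Zheng1} and stationary black holes with small hair bifurcating from RN-AdS \cite{Zheng2}, for a range of scalar masses which includes ours. None of these works follows a growing mode through the nonlinear regime, and we know of no earlier theorem which does so for \eqref{EMKG}.

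We now describe the formulation of the problem. We use ingoing null coordinates, as is common in numerical work \cite{CY}, and we reduce the system to one transport equation in the manner of Christodoulou \cite{Chr}. With $x=1/r$, we write
\[
g=x^{-2}\left(-NG\,dv^2-2N\,dv\,dx+g_{\mathbb{S}^2}\right),\qquad \mathbf{A}=A\,dv,\qquad\psi=x\phi.
\]
Infinity is at $x=0$. The unknown is $h=\phi_x$, and the Dirichlet condition says that $\phi=\int_0^xh\,dy$. Derivatives will usually be written as subscripts. We set $P=h+\phi/x$, so that $\psi_x=xP$. Given the total mass $M$ and the total charge $\QQ$, the other quantities are found from $h$ at each time by solving
\begin{equation}\label{radial}
\begin{gathered}
N_x=-x^3|P|^2N,\qquad Q_x=-q\Im(\bar\phi h),\qquad A_x=NQ,\\
Y_x=N\left[(1+x^2)|P|^2+Q^2-2|\phi/x|^2\right],
\end{gathered}
\end{equation}
with $(N,Q,A,Y)=(1,\QQ,0,-2M)$ at $x=0$, and then setting
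\begin{equation}\label{GV}
G=N(1+x^2)+x^3Y,\qquad V=N(2|\phi|^2-x^2Q^2)-xY.
\end{equation}
The outgoing null direction is $L=\partial_v-\frac12G\partial_x$, and we call its integral curves \emph{rays}. With $D_L=L-iqA$, the Klein--Gordon equation becomes
\begin{equation}\label{hEq}
D_Lh=\tfrac12G_xh-\tfrac12(V-iqNQ)\phi.
\end{equation}
A sphere is trapped when $G<0$. The RN-AdS solution is $h=0$, for which $G$ and $V$ are
\[
G_\circ=1+x^2-2Mx^3+\QQ^2x^4,\qquad V_\circ=2Mx-2\QQ^2x^2.
\]

We fix $r_0>0$ and let $x_0=1/r_0$. We call data $(M,\QQ,h_0)\in\mathbb{R}^2\times C^\infty([0,x_0];\mathbb{C})$ \emph{admissible} if
\begin{equation}\label{admissible}
G(0,x_0)<0\qquad\text{and}\qquad M<r_0+2r_0^3.
\end{equation}
These are open conditions. The number $r_0+2r_0^3$ is the mass of the extremal RN-AdS black hole of radius $r_0$. Indeed, if $1/r_+$ is the least positive zero of $G_\circ$, then
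\[
-G_\circ'(1/r_+)=2r_+^{-2}(r_++2r_+^3-M).
\]
We call $(M,\QQ)$ \emph{subextremal} if this zero exists and is simple. Every subextremal RN-AdS black hole therefore has a neighborhood of admissible data, once $r_0$ is taken slightly below $r_+$.

Informally, our main result is as follows.

\begin{theorem}\label{informal}
Admissible data give rise to a solution for all $v\geq0$, which converges outside the black hole to a single stationary black hole. If the RN-AdS black hole with parameters $(M,\QQ)$ is subextremal and linearly unstable, then for generic data the limit has hair.
\end{theorem}

The precise statements are Theorem \ref{convergenceTheorem} in Section \ref{convergenceSection} and Theorem \ref{hairTheorem} in Section \ref{hairSection}. The latter also shows that RN-AdS is asymptotically stable when the linearized energy is positive definite.

The proof draws on several known ideas. Our Lyapunov function comes from Hawking's area law \cite{Hawking}. The red-shift effect was developed as a tool for estimates by Dafermos and Rodnianski \cite{DR}, and it was combined with Hardy inequalities, for small data, in \cite{HS}. The relation between negative linearized energy and an increase of horizon area is due to Figueras, Murata, and Reall \cite{FMR} and to Hollands and Wald \cite{HW}. To obtain a unique limit we use Simon's gradient inequality \cite{Simon}. The main new ingredient is the inequality of Proposition \ref{keyProposition}, which produces a uniform red-shift without assuming closeness to any stationary solution.

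The conformal value $-2$ of the squared mass makes \eqref{hEq} regular at infinity, and we do not treat other masses or other boundary conditions. Spherical symmetry is essential to the argument. Without it, waves are stably trapped near infinity and turbulent behavior is expected; see \cite{KM}.

The paper is organized as follows. In Section \ref{constraintSection} we recover the remaining field equations, and in Section \ref{schemeSection} we construct local solutions. Global bounds are proved in Section \ref{redshiftSection}. In Section \ref{LSSection} we show that the flux through the horizon controls the gradient of the energy, and in Section \ref{convergenceSection} we deduce convergence. We study when the limit has hair in Section \ref{hairSection}, and we close with some open questions in Section \ref{conclusion}.

\subsection{Formulas for the constraints}\label{constraintSection}

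We let
\[
B=-\log N,\qquad S=3+x^2-x^4Q^2+2|\psi|^2,\qquad w=D_L\phi,\qquad\zeta=D_L\psi=xw-\tfrac12G\phi.
\]
Then $B\geq0$ and $B_x=x|\psi_x|^2$. From \eqref{radial} and \eqref{GV} we have
\begin{equation}\label{Gx}
G_x=3x^2Y+N(2x+x^3Q^2-2x|\phi|^2),\qquad (G/x^3)_x=-NS/x^4.
\end{equation}
Every smooth solution of \eqref{hEq} also satisfies
\begin{equation}\label{charge}
LQ=q\Im(\bar\phi w)
\end{equation}
and the Raychaudhuri equation
\begin{equation}\label{Ray}
G_v+G\,LB=-2x|\zeta|^2.
\end{equation}

To see this, note that \eqref{hEq} gives $w_x=-\frac12(V+iqNQ)\phi$. Both sides of \eqref{charge} vanish at $x=0$, and both have $x$-derivative $q\Im(\bar hw)-\frac12q^2NQ|\phi|^2$. Next, we compute
\begin{align*}
(\zeta/x)_x&=-\frac{G\psi_x}{2x^2}+\frac{N\psi}{x^3}-\frac{iqNQ\psi}{2x},\\
(LB)_x&=-\tfrac12NS|\psi_x|^2+2\Re(\bar\psi_x\zeta)+\frac{2N}{x}\Re(\bar\psi_x\psi)-x^3NQQ_x.
\end{align*}
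Together with \eqref{Gx}, these give
\[
\partial_x\left[\frac{G_v}{x^3}+\frac{G\,LB}{x^3}+\frac{2|\zeta|^2}{x^2}\right]=2NQ\left(LQ-q\Im(\bar\phi w)\right)=0.
\]
As $x\to0$, the three terms in brackets tend to $0$, $-2|h(v,0)|^2$, and $2|h(v,0)|^2$. This proves \eqref{Ray}.

The equations for $Q_x$ and $LQ$ are Maxwell's equations. The equation for $N_x$, together with \eqref{Gx} and \eqref{Ray}, gives the $(\partial_x,\partial_x)$, $(\partial_x,L)$, and $(L,L)$ components of Einstein's equations. The angular components follow from the contracted Bianchi identity. It is therefore enough to study \eqref{hEq}.

\section{Iterative scheme}\label{schemeSection}

The map $h\mapsto\phi/x=\int_0^1h(yx)\,dy$ is bounded on $L^2$ and on each $C^k$. By \eqref{radial}, \eqref{GV}, and the first formula in \eqref{Gx}, the map
\begin{equation}\label{coefficients}
h\mapsto(\phi,N,Q,A,Y,V,G,G_x)
\end{equation}
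is therefore real analytic, and Lipschitz on bounded sets, from $L^2$ to $C^0$ and from $C^{k-1}$ to $C^k$ for $k\geq1$. We will use this gain of one derivative repeatedly.

\begin{proposition}\label{local}
\textup{(a)} Admissible data give rise to a unique smooth solution of \eqref{hEq} on $[0,T)\times[0,x_0]$, for some $T>0$. It depends continuously on the data, and it can be continued as long as $\|h(v)\|_{C^1}$ is bounded. At each fixed $x$, each of the conditions $G<0$ and $G\leq0$ persists forward in time.

\textup{(b)} Let $h$ be such a solution on $[0,T]\times[0,x_0]$, and let $h_1\in C^\infty[0,x_0]$. For small $\lambda\in\mathbb{R}$ there is a solution $h^\lambda$, with the same $M$ and $\QQ$, such that $h^\lambda(T)=h(T)+\lambda h_1$ and $h^\lambda\to h$ in $C^\infty([0,T]\times[0,x_0])$ as $\lambda\to0$.
\end{proposition}

\begin{proof}
The map \eqref{coefficients} has the same properties on $[-1,x_0+1]$. Let $\chi$ be a cutoff function supported in the interior of this interval and equal to $1$ on $[0,x_0]$. For a smooth forcing $f$, consider the scheme
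\[
h^{n+1}_v=\chi\left[\tfrac12(G^nh^{n+1})_x+iqA^nh^{n+1}-\tfrac12(V^n-iqN^nQ^n)\phi^n\right]+f.
\]
The characteristics stay in the interval in both directions of time. Integrating along them, we find that the iterates are bounded in $C^1$ and contract in $C^0$, for a time determined by the $C^1$ norms of the data and of $f$. The equation for $\partial_x^kh^{n+1}$ is linear in this quantity, with coefficients controlled by the $C^{k-1}$ norms of the iterates. Hence the limit is smooth. Differences of solutions are estimated in the same way, so the cut-off equation is locally well posed in $C^\infty$, both forward and backward.

For (a), we take $f=0$, extend the data, and restrict the solution to $[0,x_0]$. The restriction solves \eqref{hEq}, since the coefficients at $x$ depend only on the values of $h$ on $[0,x]$. The statement about the sign of $G$ follows from \eqref{Ray}. Since $G(v,0)=1$ and $G(v,x_0)<0$, backward rays stay in $[0,x_0]$, and this gives uniqueness.

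For (b), we extend $h$ smoothly in $x$ and choose $f$ so that the extension solves the cut-off equation. Then $f=0$ on $[0,x_0]$. We solve backward from an extension of $h(T)+\lambda h_1$ and use continuous dependence.
\end{proof}

\subsection{List of constants}

We will see in Proposition \ref{Hardy} that admissible data have $M>0$. We set
\[
\delta=r_0+2r_0^3-M>0,\qquad x_1=x_0/4,\qquad x_2=(4M)^{-1/3},\qquad\kappa=x_2^2\delta.
\]
The letter $C$ denotes constants depending only on $q$, $r_0$, $M$, $\QQ$, and an upper bound for $\|h_0\|_{C^3}$. In particular, they never depend on time.

\section{The red-shift effect for large data}\label{redshiftSection}

We define the energy outside the sphere $(v,x)$ by
\begin{equation}\label{energy}
\mathcal{E}=\frac{G}{x^3}-\frac1{x^3}-\frac1x+2M
=\int_0^x\left[\frac{(1-N)(3+y^2)}{y^4}+NQ^2-\frac{2N|\psi|^2}{y^4}\right]dy.
\end{equation}
The second equality follows from \eqref{Gx}. We control the negative term with a nonlinear Hardy inequality.

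\begin{proposition}\label{Hardy}
Let $W$ be smooth, positive, and nonincreasing on $[0,\infty)$, and let $\Omega(b)=\int_0^bW$. Then
\[
\mathcal{I}_W:=\int_0^x\frac{3\Omega(B)-2W(B)|\psi|^2}{y^4}\,dy\geq\frac13\int_0^x\frac{\Omega(B)}{y^4}\,dy.
\]
In particular,
\begin{equation}\label{positive}
\mathcal{E}\geq\int_0^x(1-N)\left(\frac1{y^2}+\frac1{3y^4}\right)dy\geq0.
\end{equation}
For admissible data we have $M>0$ and $x_2<x_0$, and $G\geq\frac12$ on $[0,x_2]$.
\end{proposition}

\begin{proof}
Let $\omega=y^{-3}-x^{-3}$. We integrate by parts, using that $W(B)$ is nonincreasing in $y$, and then use $\omega y^3\leq1$:
\[
3\int_0^x\frac{W|\psi|^2}{y^4}\,dy\leq2\int_0^x\omega W|\psi||\psi_y|\,dy
\leq2\left(\int_0^x\frac{W|\psi|^2}{y^4}\,dy\right)^{1/2}\left(\int_0^x\omega WB_y\,dy\right)^{1/2}.
\]
The last integral equals $3\int_0^x\Omega(B)y^{-4}\,dy$. Thus $\int W|\psi|^2y^{-4}\leq\frac43\int\Omega y^{-4}$, which is the first claim. The choice $W(b)=e^{-b}$ gives \eqref{positive}. Hence $G\geq1+x^2-2Mx^3$, and the remaining claims follow.
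\end{proof}

We next introduce
\[
Z(v,x)=\int_0^xy|h(v,y)|^2\,dy.
\]

\begin{proposition}\label{keyProposition}
Every smooth solution of \eqref{hEq} satisfies
\begin{equation}\label{key}
2LZ\leq-\frac{G_x}{x^2}-2\left(\frac1x+\frac2{x^3}-M\right)+\frac{G}{x^3}\left(4+2B-|\psi|^2\right).
\end{equation}
\end{proposition}

\begin{proof}
We multiply \eqref{hEq} by $4x\bar h$, take the real part, and integrate. Using the equation for $Q_x$, we find
\[
2LZ=\int_0^x\left[(yG_y-G)|h|^2-yV(|\phi|^2)_y-yN(Q^2)_y\right]dy.
\]
From \eqref{GV} and \eqref{Gx} we have $yG_y=3G-NS$ and $y^2V=NS-G-2N$. We also have
\begin{align*}
|P|^2&=|h|^2+\frac{(|\phi|^2)_y}{y}+\frac{|\phi|^2}{y^2},\\
\left(\frac{G_y}{y^2}\right)_y&=NS|P|^2+N\left[y(Q^2)_y+4Q^2-\frac{2+4|\phi|^2}{y^2}-\frac{2(|\phi|^2)_y}{y}\right].
\end{align*}
We use the last identity to eliminate $(Q^2)_y$. The integrand becomes
\[
-\left(\frac{G_y}{y^2}-\frac2y+\frac{G|\phi|^2}{y}\right)_y+2G|P|^2+\frac{2(1-N)}{y^2}+4NQ^2-\frac{4N|\psi|^2}{y^4}.
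\]
The expression being differentiated tends to $-6M$ as $y\to0$. Since $|P|^2=B_y/y^3$, we may use \eqref{Gx} to write
\[
\int_0^xG|P|^2\,dy=\frac{BG}{x^3}+\int_0^x\frac{BNS}{y^4}\,dy.
\]
We now take $W(b)=(1+b)e^{-b}$, for which $\Omega(B)=2-2N-BN$. Comparing with \eqref{energy}, we arrive at the identity
\begin{multline*}
2LZ=-\frac{G_x}{x^2}+\frac2x-6M+\frac{G}{x^3}(2B-|\psi|^2)+4\mathcal{E}\\
-2\mathcal{I}_W-2\int_0^x\left[\frac{1-N-BN}{y^2}+BNQ^2\right]dy.
\end{multline*}
The second line is nonpositive, by Proposition \ref{Hardy} and because $(1+B)e^{-B}\leq1$. Substituting the first expression for $\mathcal{E}$ from \eqref{energy} gives \eqref{key}.
\end{proof}

\begin{proposition}\label{global}
For admissible data the solution exists for all $v\geq0$, and $N\geq1/C$. Along every segment of a ray in $[0,x_0]$,
\begin{equation}\label{redshift}
\exp\left(\frac12\int_s^tG_x\,dv\right)\leq Ce^{-\kappa(t-s)},\qquad s\leq t.
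\end{equation}
For each $k$, the norm $\|h(v)\|_{C^k}$ is bounded uniformly in $v$, in terms of the parameters and $\|h_0\|_{C^k}$.
\end{proposition}

\begin{proof}
We first bound $h$ in $L^2$. Since $G(v,x_0)<0$, \eqref{admissible} gives
\[
\mathcal{E}(v,x_0)<2M-r_0-r_0^3<r_0+3r_0^3.
\]
The weight in \eqref{positive} has integral $3r_0+7r_0^3$ over $[x_1,x_0]$, and $N$ is nonincreasing in $x$. Hence $1-N\leq3/7$ on $[0,x_1]$. On that interval we then have $B\leq2(1-N)$, and so $\int_0^{x_1}By^{-4}\,dy\leq C$ by \eqref{positive}. Integration by parts gives
\begin{equation}\label{Pnorm}
\int_0^x|h|^2\,dy+\frac{|\phi|^2}{x}\leq\int_0^x|P|^2\,dy=\frac{B}{x^3}+3\int_0^x\frac{B}{y^4}\,dy.
\end{equation}
Let $B_0$ and $Z_0$ be the values of $B$ and $Z$ at $x_0$. From \eqref{Pnorm} we get $|\phi(v,x_1)|\leq C$ and $Z_0\leq C(1+B_0)$. Integrating from $x_1$ to $x_0$ and using the Cauchy--Schwarz inequality, we then get
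\[
B_0\leq C(1+Z_0),\qquad|\psi(v,x_0)|\leq C+(B_0\log4)^{1/2}.
\]

At $x_0$ we have $Z_v\leq LZ$, because $G<0$ there. Therefore \eqref{key} and \eqref{Gx} imply
\[
2Z_0'\leq x_0^{-3}\left[NS+G(1+2B_0-|\psi|^2)\right]_{x=x_0}-2\delta.
\]
Since $\log4<2$, we have $|\psi(v,x_0)|^2\leq2B_0$ when $B_0$ is large. In that case the term containing $G$ is negative, while $NS\leq e^{-B_0}(3+x_0^2+4B_0)$, which is small. Thus $Z_0'<0$ whenever $B_0$ exceeds a fixed constant, and hence whenever $Z_0$ exceeds a fixed constant. It follows that $Z_0$, $B_0$, and $\|h\|_{L^2}$ are bounded. All of the quantities in \eqref{coefficients} are then bounded, and we also have $B+|\psi|^2\leq Cx^3$ and $|G-1|\leq Cx^2$.

We turn to \eqref{redshift}. Multiplying \eqref{key} by $x^2/2$ gives
\[
L(x^2Z)+\tfrac12G_x\leq-x^2\left(\frac1x+\frac2{x^3}-M\right)+\frac{G}{2x}(4+2B-|\psi|^2)-xGZ.
\]
On $[x_2,x_0]$ the right-hand side is at most $-\kappa+C|G|$. On $[0,x_2]$ it is bounded, since its singular terms combine to $2(G-1)/x$. As $G\geq\frac12$ there, we conclude that
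\[
L(x^2Z)+\tfrac12G_x\leq-\kappa+C|G|\qquad\text{on }[0,x_0].
\]
By \eqref{Ray}, $LG\leq-(LB+\frac12G_x)G$, so the condition $G\leq0$ persists along rays. A ray $x=\xi(v)$ satisfies $\xi'=-G/2$, and it therefore changes direction at most once. Hence $\int|G|\,dv\leq4x_0$ along it, and \eqref{redshift} follows by integration.

Finally, differentiating \eqref{hEq} gives
\[
D_L\partial_x^kh=\tfrac{k+1}2G_x\partial_x^kh+R_k.
\]
By \eqref{coefficients}, $R_0$ is bounded in terms of $\|h\|_{L^2}$, and $R_k$ is bounded in terms of $\|h\|_{C^{k-1}}$ for $k\geq1$. We integrate along backward rays, use \eqref{redshift}, and induct on $k$. This gives the uniform bounds, and Proposition \ref{local} then gives global existence.
\end{proof}

The apparent horizon is located at
\[
x_H(v)=\min\{x:G(v,x)\leq0\}\in(x_2,x_0).
\]
By Proposition \ref{local} it is nonincreasing, and no ray starting from $x\geq x_H(v)$ reaches infinity. This is our Lyapunov function. We define the final radius to be $r_\infty=\lim_{v\to\infty}1/x_H(v)$.

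\section{The \L ojasiewicz--Simon framework}\label{LSSection}

In this section we fix $\ell\in[x_2,x_0]$, and $\|\cdot\|$ denotes the norm of $C^0[0,\ell]$. We regard the energy $\mathcal{E}$ at $x=\ell$ as an analytic function $E(\phi)$ on the real Banach space
\[
X=\left\{\phi\in C^1([0,\ell];\mathbb{C}):\phi(0)=0,\ (\ell-x)\phi_x\in C^1\right\}.
\]
We let $\gamma=G(\ell)$ and $\alpha=A(\ell)$, and we define
\[
\tilde G=G-\gamma x^3/\ell^3,\qquad\tilde V=V+\gamma x/\ell^3,\qquad\tilde A=A-\alpha.
\]

Let a dot denote the variation in a direction $\eta\in X$. By \eqref{energy},
\[
\dot E=\int_0^\ell\left[\frac{NS\dot B}{x^4}+2NQ\dot Q-\frac{4N\Re(\bar\phi\eta)}{x^2}\right]dx.
\]
We write $NS/x^4=-(\tilde G/x^3)_x$ and $NQ=\tilde A_x$, and integrate by parts. The first two terms become
\[
2\int_0^\ell\left[\tilde G\Re(\bar P\dot P)+q\tilde A\Im(\bar\eta h+\bar\phi\eta_x)\right]dx.
\]
One more integration by parts gives $\dot E=2\Re\int_0^\ell\bar\eta\,\mathcal{F}(\phi)\,dx$, where
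\begin{equation}\label{gradient}
\mathcal{F}(\phi)=-(\tilde Gh)_x+\tilde V\phi-iq(2\tilde Ah+NQ\phi).
\end{equation}
There are no boundary terms, since $\eta(0)=0$ and $\tilde G(\ell)=\tilde A(\ell)=0$. In this notation \eqref{hEq} reads
\begin{equation}\label{gradientForm}
2(\partial_v-iq\alpha)h=-\mathcal{F}(\phi)+\gamma\ell^{-3}\left((x^3h)_x+x\phi\right).
\end{equation}

We call a smooth $\phi_*\in X$ a \emph{stationary black hole} of radius $1/\ell$ if
\[
\mathcal{F}(\phi_*)=0,\qquad G_*>0\text{ on }[0,\ell),\qquad G_*(\ell)=0,\qquad G_*'(\ell)<0.
\]
Then $e^{iqA_*(\ell)v}\phi_*$ solves \eqref{hEq}, and its metric is static for $x<\ell$. We say that it has \emph{hair} if $\phi_*\not\equiv0$.

Since $\tilde G\in C^2$ vanishes at $\ell$, we have $\tilde G/(\ell-x)\in C^1$, and so $\mathcal{F}:X\to C^0$ is analytic. At a stationary black hole, $\mathcal{F}'(\phi_*)$ is the sum of $\eta\mapsto-(G_*\eta_x)_x$ and an operator which is bounded from $X$ to $C^1$. The first is an isomorphism from $X$ to $C^0$, with inverse given by $\eta_x=G_*^{-1}\int_x^\ell f\,dy$. The second is compact as a map into $C^0$. Hence $\mathcal{F}'(\phi_*)$ is Fredholm of index zero.

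We use the following form of the gradient inequality \cite[Theorem 2]{FM}. Let $X\subset\tilde X\subset X^*$ be continuous embeddings of Banach spaces, such that the induced bilinear form on $X$ is definite. Let $E$ be a $C^2$ function on $X$ whose gradient is a real analytic map into $\tilde X$. Suppose that the gradient vanishes at $\phi_*$ and that its derivative there is Fredholm of index zero. Then for some $\theta\in[\frac12,1)$, the $\tilde X$ norm of the gradient bounds a positive multiple of $|E(\phi)-E(\phi_*)|^\theta$ near $\phi_*$. We take $\tilde X=C^0$ with the real $L^2$ pairing. Near each stationary black hole, we obtain
\begin{equation}\label{LS}
|E(\phi)-E(\phi_*)|^\theta\leq C_*\|\mathcal{F}(\phi)\|.
\end{equation}

In our problem energy is lost only through the horizon, so we must bound $\mathcal{F}$ by the flux there. We begin with a version of Gronwall's inequality.

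\begin{proposition}\label{sideways}
Let $m\geq0$ and $f\geq0$ be continuous. Suppose that for $t_0\leq t\leq t_1$ and $0\leq x\leq\ell$,
\[
m(t,x)\leq Ke^{-\kappa(t-t_0)}m_0+K\int_{t_0}^te^{-\kappa(t-s)}\left[f(s)+\int_x^\ell m(s,y)\,dy\right]ds.
\]
Then
\[
\|m(t)\|\leq Ke^{2K\ell/\kappa}\left(e^{-\kappa(t-t_0)/2}m_0+\int_{t_0}^te^{-\kappa(t-s)/2}f(s)\,ds\right).
\]
\end{proposition}

\begin{proof}
Let $\bar m(t)=\sup_xe^{-2K(\ell-x)/\kappa}m(t,x)$. The hypothesis gives
\[
\bar m(t)\leq Ke^{-\kappa(t-t_0)}m_0+\int_{t_0}^te^{-\kappa(t-s)}\left[Kf(s)+\tfrac\kappa2\bar m(s)\right]ds,
\]
and we apply the usual Gronwall inequality to $e^{\kappa t}\bar m(t)$.
\end{proof}

For a solution with admissible data, we now set
\[
\epsilon(v)=x_H(v)-\ell,\qquad\beta(v)=|\zeta(v,\ell)|,\qquad\vartheta(v)=q\int_0^v\alpha\,ds,\qquad\hat h=e^{-i\vartheta}h.
\]

\begin{proposition}\label{observation}
Suppose that $\epsilon\geq0$ on $[t_0,t_1]$. Then for $t_0\leq s\leq t\leq t_1$,
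\begin{equation}\label{flux}
\int_s^t\beta^2\,dv\leq C\epsilon(s)+C\int_s^t\epsilon^2\,dv,
\end{equation}
\begin{equation}\label{observe}
\|\hat h_v(t)\|^2+\|\mathcal{F}(\phi(t))\|^2\leq Ce^{-\kappa(t-t_0)}+C\int_{t_0}^te^{-\kappa(t-v)/2}(\beta^2+\epsilon^2)\,dv.
\end{equation}
The right-hand side of \eqref{observe} is at most $C(e^{-\kappa(t-t_0)}+\epsilon(t_0))$.
\end{proposition}

\begin{proof}
We have $0\leq\gamma\leq C\epsilon$. Let $n(v)=N(v,\ell)$, so that $1/C\leq n\leq1$. At $x=\ell$, equation \eqref{Ray} reads
\begin{equation}\label{gammaEq}
n\,(\gamma/n)_v=\tfrac12\gamma^2B_x-2\ell\beta^2.
\end{equation}
Dividing by $n$ and integrating gives \eqref{flux}.

To prove \eqref{observe}, we normalize the time variable and the gauge at $x=\ell$ instead of at infinity. We let $\partial_\tau=n^{-1}\partial_v$ and
\[
\hat\phi=e^{-i\vartheta}\phi,\qquad(\hat N,\hat Y,\hat G,\hat V,\hat A)=n^{-1}(N,Y,G,V,A-\alpha).
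\]
These quantities, together with $Q$, satisfy \eqref{radial}, \eqref{GV}, \eqref{hEq}, and \eqref{Gx}, with $\partial_\tau$ in place of $\partial_v$. At $x=\ell$ we have $\hat N=1$, $\hat A=0$, and $\ell^3\hat Y=\gamma/n-1-\ell^2$. By the definition of $\zeta$, by \eqref{charge}, and by \eqref{gammaEq}, we also have
\[
|\hat\phi_\tau|+|Q_\tau|+|\hat Y_\tau|\leq C(\beta+\epsilon)\qquad\text{at }x=\ell.
\]
Let $u=\hat h_\tau$ and
\[
U(v,x)=\beta+\epsilon+\left|\int_x^\ell|u|\,dy\right|.
\]
We differentiate \eqref{radial} in $\tau$ and integrate from $\ell$ to $x$. This shows, in turn, that $\hat\phi_\tau$, $\hat N_\tau$, $Q_\tau$, and $\hat A_\tau$ are bounded by $CU$, and that $|\hat Y_\tau|\leq C(1+|\log x|)U$. In the formulas for $G$, $V$, and $G_x$, the quantity $Y$ is always multiplied by a positive power of $x$. Hence $\hat G_\tau$, $\hat V_\tau$, and $\hat G_{x\tau}$ are bounded by $CU$ as well. Differentiating \eqref{hEq} in $\tau$, and using the bound for $h_x$, we obtain
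\[
\left|(L-iq\tilde A)u-\tfrac12G_xu\right|\leq CU.
\]

Consider the backward ray $\xi(v)$ from a point $(t,x)$ with $x<\ell$. Since $G(t,x)>0$, we have $G>0$ along it, and so $\xi(v)\geq x$. We also have $\xi(v)<x_H(v)$. Otherwise the ray would reach the position $x_H(v)$ at a time no earlier than $v$, and $G\leq0$ at any such point. Since $u$ is bounded, it follows that
\[
U(v,\xi(v))\leq C(\beta+\epsilon)+\int_x^\ell|u(v,y)|\,dy.
\]
By \eqref{redshift}, we may apply Proposition \ref{sideways} with $m=|u|$ and $f=\beta+\epsilon$. The Cauchy--Schwarz inequality then gives \eqref{observe} for $\hat h_v$.

By \eqref{gradientForm}, $\|\mathcal{F}\|\leq2\|\hat h_v\|+C\epsilon$. As $\epsilon$ is nonincreasing, $\epsilon(t)^2$ is also bounded by the right-hand side of \eqref{observe}. The last claim follows by applying \eqref{flux} on intervals of length at most one.
\end{proof}

\section{Bootstrap argument and convergence}\label{convergenceSection}

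We can now give the precise form of the first half of Theorem \ref{informal}.

\begin{theorem}\label{convergenceTheorem}
Let $q\in\mathbb{R}$, and let $(M,\QQ,h_0)$ be admissible. The solution exists on $[0,\infty)\times[0,x_0]$ and is bounded in every $C^k$. There are a stationary black hole $\phi_*$, with mass $M$, charge $\QQ$, and radius $r_\infty$, and a real function $\vartheta$, such that
\[
e^{-i\vartheta(v)}\phi(v)\to\phi_*,\qquad(N,G,Q,A)(v)\to(N_*,G_*,Q_*,A_*)
\]
in $C^\infty[0,1/r_\infty]$ as $v\to\infty$. The surface gravity of the limit satisfies
\[
-\tfrac12G_*'(1/r_\infty)\geq r_\infty^{-2}(r_\infty+2r_\infty^3-M)>0.
\]
\end{theorem}

\begin{proof}
Existence and boundedness were proved in Proposition \ref{global}. We take $\ell=1/r_\infty$, so that $\epsilon$ decreases to zero. In this proof, constants may depend on the solution.

By Proposition \ref{observation} with $t_0=t/2$, we have $\mathcal{F}(\phi(t))\to0$. The set of limit points of $\phi(t)$ in $C^\infty[0,\ell]$ is nonempty and compact. Each limit point satisfies $\mathcal{F}(\phi_*)=0$, $G_*\geq0$, and $G_*(\ell)=0$. We apply \eqref{key} to the solution $e^{iqA_*(\ell)v}\phi_*$. At a zero $x$ of $G_*$ we have $LZ=0$, and so
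\[
-\tfrac12G_*'(x)\geq x^2(x^{-1}+2x^{-3}-M)\geq\kappa.
\]
Since $G_*\geq0$, there is no zero in $[0,\ell)$. Thus every limit point is a stationary black hole obeying the stated bound. As $G_{xx}$ is bounded, it also follows that
\begin{equation}\label{transversal}
G_x(v,\cdot)\leq-\kappa\quad\text{on }[\ell,x_H(v)]\quad\text{for large }v.
\end{equation}

By \eqref{energy} and \eqref{transversal}, for any limit point and for large $v$,
\[
E(\phi(v))-E(\phi_*)=\gamma/\ell^3\geq\kappa\epsilon/\ell^3.
\]
We cover the set of limit points by finitely many neighborhoods on which \eqref{LS} holds. This gives $\theta\in[\frac12,1)$ such that $\epsilon^\theta\leq C\|\mathcal{F}(\phi)\|$ for large $v$.

We take $t_0=T$ large in \eqref{observe}, integrate over $[T,t_1]$, and use \eqref{flux}. The result is
\[
\int_T^{t_1}\epsilon^{2\theta}\,dv\leq C+C\int_T^{t_1}\epsilon^2\,dv.
\]
Since $\theta<1$ and $\epsilon\to0$, the last term can be absorbed. Thus $\epsilon^{2\theta}$ is integrable, and by monotonicity $\epsilon(t)=O(t^{-1/(2\theta)})$. If we instead integrate over $[2T,3T]$, we find
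\begin{equation}\label{bootstrap}
T\epsilon(3T)^{2\theta}+\int_{2T}^{3T}\|\hat h_v\|^2\,dv\leq C\left(e^{-\kappa T}+\epsilon(T)+T\epsilon(T)^2\right).
\end{equation}
If $\epsilon=O(t^{-a})$ with $0<a\leq1$, then the right-hand side is $O(T^{1-2a})$, and so $\epsilon=O(t^{-a/\theta})$. After finitely many steps we reach an exponent $a>1$. The right-hand side of \eqref{bootstrap} is then $O(T^{-a})$, and
\[
\int_{2T}^{3T}\|\hat h_v\|\,dv\leq CT^{(1-a)/2}.
\]
Summing over $T=(3/2)^j$ shows that $\|\hat h_v\|$ is integrable. Hence $\hat h$ converges in $C^0[0,\ell]$, and by interpolation it converges in every $C^k[0,\ell]$. The other quantities converge by \eqref{coefficients}.
\end{proof}

We call $\phi_*$ the \emph{final state} of the solution. It is unique up to a constant phase.

\section{Instability and the formation of hair}\label{hairSection}

In this section $(M,\QQ)$ is subextremal and $\ell=1/r_+$. The operator $\mathcal{L}=\mathcal{F}'(0)$ and its quadratic form are
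\begin{gather*}
\mathcal{L}\eta=-(G_\circ\eta_x)_x+V_\circ\eta-iq\QQ\left(2(x-\ell)\eta_x+\eta\right),\\
\mathcal{H}[\eta]=\int_0^\ell\left[G_\circ|\eta_x|^2+V_\circ|\eta|^2+2q\QQ(x-\ell)\Im(\bar\eta\eta_x)\right]dx.
\end{gather*}
Since $E$ is an even analytic function of $h\in L^2(0,\ell)$, for small $h$ we have
\begin{equation}\label{expansion}
G(\ell)/\ell^3=E(\phi)-E(0)=\mathcal{H}[\phi]+O(\|h\|_{L^2}^4).
\end{equation}
We define
\[
\mu=\inf\left\{\mathcal{H}[\eta]:\eta\in X,\ \|\eta\|_{L^2}=1\right\},
\]
and we call RN-AdS \emph{linearly unstable} if $\mu<0$. We show in Remark \ref{finalRemark} that this holds whenever there is a growing mode.

We call $(M,\QQ)$ \emph{nondegenerate} if $\mathcal{L}:X\to C^0$ is injective, and hence invertible. For fixed $q$, the nondegenerate parameters form an open and dense set. Indeed, $x=\ell$ is a regular singular point of $\mathcal{L}\eta=0$ with both exponents zero. The $C^1$ solutions are thus multiples of the analytic solution with $\eta(\ell)=1$. The value of this solution at $x=0$ is a real analytic function of $(r_+,\QQ)$ on the connected set $\{r_+>0,\ \QQ^2<r_+^2+3r_+^4\}$ of subextremal parameters. It is nonzero when $\QQ=0$, because $\mathcal{H}$ is then positive.

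\begin{proposition}\label{isolation}
If $(M,\QQ)$ is nondegenerate, there is $\rho>0$ such that every stationary black hole with hair and with these parameters satisfies $\sup|\phi_*'|\geq\rho$.
\end{proposition}

\begin{proof}
Suppose that $h_*=\phi_*'$ is small in $C^0$. Then $G_*$ is close to $G_\circ$ in $C^2$ on bounded intervals, so its horizon $\ell_*$ is close to $\ell$. Moreover, $G_*/(\ell_*-x)$ is bounded below and is bounded in $C^1$. By \eqref{gradient}, $(G_*h_*)_x$ is small, so $\phi_*$ is small in the space $X$ associated with $\ell_*$. After we rescale $[0,\ell_*]$ to $[0,\ell]$, the map $\mathcal{F}$ depends smoothly on $\ell_*$ and vanishes at $\phi=0$. The implicit function theorem gives $\phi_*=0$.
\end{proof}

The next proposition shows that convergence to an unstable RN-AdS black hole is destroyed by arbitrarily small perturbations.

\begin{proposition}\label{escape}
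Let $(M,\QQ)$ be nondegenerate with $\mu<0$, and let $h_0$ be admissible data with final state $\phi_*=0$. Then $h_0$ is a limit in $C^\infty$ of admissible data with the same $M$ and $\QQ$, and with $r_\infty>r_+$.
\end{proposition}

\begin{proof}
We fix $\eta_*\in C^\infty[0,x_0]$ with $\eta_*(0)=0$ and $\mathcal{H}[\eta_*]=-1$. We will choose $\sigma>0$ small, then $T$ large, and then $\lambda>0$ small. Constants may depend on $\eta_*$, but not on these three choices. Let $h^\lambda$ be given by Proposition \ref{local}(b), with $h^\lambda(T)=h(T)+\lambda\eta_*'$. Its data are admissible and tend to $h_0$ as $\lambda\to0$, so it extends to all $v\geq0$. Suppose, for a contradiction, that its final radius is at most $r_+$. Then $x_H^\lambda\geq\ell$ for all time.

We first show that $h^\lambda$ stays small. By the inverse function theorem, $\|\phi\|_X\leq C\|\mathcal{F}(\phi)\|$ on a fixed ball about $0$ in $X$. By our choices of $T$ and $\lambda$, and by \eqref{transversal}, we can make $\|\phi^\lambda(T)\|_X$ and $x_H^\lambda(T/2)-\ell$ as small as we wish. Proposition \ref{observation} with $t_0=T/2$ then makes $\|\mathcal{F}(\phi^\lambda(v))\|$ uniformly small for $v\geq T$. By continuity, $\phi^\lambda$ cannot leave the ball, and so it stays small in $X$. Interpolating with the $C^3$ bound, we may arrange that
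\[
\|h(v)\|_{C^2[0,\ell]}+\|h^\lambda(v)\|_{C^2[0,\ell]}\leq\sigma\quad\text{for }v\geq T,\qquad\ell':=x_H(T)\leq\ell+\sigma^2.
\]

Let $\eta=e^{-iq\QQ\ell(v-T)}(\phi^\lambda-\phi)$. On $[0,\ell]$ we have
\begin{equation}\label{difference}
2\eta_{xv}=-\mathcal{L}\eta+f,\qquad\|f\|+\|f_v\|\leq C\sigma\|\eta_x\|_{C^2[0,\ell]}.
\end{equation}
Indeed, consider the nonlinear part of \eqref{hEq} and its time derivative, with $h_v$ eliminated by means of \eqref{hEq}. Both are smooth maps from $C^2$ to $C^0$ which vanish to second order at $h=0$. For $t>T$ we set
\[
I^2=\int_T^t\|\eta_x\|_{C^2[0,\ell']}^2\,dv,\qquad J^2=\int_T^t|\eta_v(v,\ell)|^2\,dv.
\]
We claim that
\begin{equation}\label{IJ}
I\leq C(\lambda+J).
\end{equation}

The function $u=\eta_{xv}$ satisfies
\[
2u_v-G_\circ u_x-2iq\QQ(x-\ell)u=G_\circ'u-(V_\circ-iq\QQ)\eta_v+f_v,
\]
and $|\eta_v(v,x)|\leq|\eta_v(v,\ell)|+\int_x^\ell|u|\,dy$. On $[0,\ell]$ we have $\frac12G_\circ'\leq-\kappa+CG_\circ$, so \eqref{redshift} holds for the rays of $G_\circ$. These rays move toward $\ell$ backward in time. Proposition \ref{sideways} and Young's inequality therefore bound the norm of $u$ in $L^2((T,t);C^0[0,\ell])$ by $C(\lambda+J+\sigma I)$. Since $\mathcal{L}$ is invertible, \eqref{difference} gives the same bound for $\eta_x$. As $\ell'-\ell\leq\sigma^2$, we conclude that
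\[
\|\eta_x\|_{L^2((T,t)\times(0,\ell'))}\leq C(\lambda+J+\sigma I).
\]

To recover the derivatives, we use the rays of the unperturbed solution. For $v\geq T$ we have $G(v,\ell')\leq0$, so backward rays stay in $[0,\ell']$. For $k=0,1,2$,
\[
\left(D_L-\tfrac{k+1}2G_x\right)\partial_x^k(h^\lambda-h)=R_k.
\]
By \eqref{coefficients} and the $C^3$ bounds, on $[0,\ell']$ we have $|R_0|\leq C\|\eta_x\|_{L^2(0,\ell')}$, and $|R_k|\leq C\|\eta_x\|_{C^{k-1}[0,\ell']}$ for $k=1,2$. We apply \eqref{redshift} and Young's inequality for each $k$ in turn. This gives $I\leq C(\lambda+J+\sigma I)$, and \eqref{IJ} follows for small $\sigma$.

Finally, \eqref{difference} and the symmetry of $\mathcal{L}$ give
\begin{equation}\label{linearEnergy}
\frac{d}{dv}\mathcal{H}[\eta]=-2|\eta_v(v,\ell)|^2+2\Re\int_0^\ell\bar\eta_vf\,dx.
\end{equation}
Thus $\mathcal{H}[\eta(t)]+2J^2\leq-\lambda^2+C\sigma I^2$. For small $\sigma$, \eqref{IJ} then implies
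\[
\mathcal{H}[\eta(t)]+J^2\leq-\lambda^2/2\qquad\text{for all }t>T.
\]
Since $\mathcal{H}[\eta(t)]$ is bounded, $J$ is bounded as $t\to\infty$, and hence so is $I$. However, $\mathcal{H}[\eta(t)]\leq-\lambda^2/2$ forces $\|\eta_x(t)\|\geq\lambda/C$ for all $t>T$, so that $I\to\infty$. This is a contradiction.
\end{proof}

We are now in a position to complete the proof of Theorem \ref{informal}.

\begin{theorem}\label{hairTheorem}
Fix $q\in\mathbb{R}$ and $r_0>0$. In \textup{(a)} and \textup{(b)}, let $(M,\QQ)$ be subextremal with $(M,\QQ,0)$ admissible.

\textup{(a)} If $\mu>0$, then RN-AdS is asymptotically stable. That is, if $h_0$ is small in $C^3$, then $h(v)$ is small in $C^1[0,1/r_+]$ for all $v\geq0$, and the final state is $\phi_*=0$.

\textup{(b)} If $\mu<0$, there are data $h_0$, arbitrarily small in $C^\infty$, whose final state has hair and has radius $r_\infty>r_+$. If $(M,\QQ)$ is also nondegenerate, then $\sup|\phi_*'|\geq\rho$, where $\rho>0$ does not depend on $h_0$.

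\textup{(c)} Let $\mathcal{D}\subset\mathbb{R}^2\times C^\infty[0,x_0]$ be the open set of all admissible data for which $(M,\QQ)$ is subextremal and $\mu<0$. The final state has hair for all data in an open and dense subset of $\mathcal{D}$.
\end{theorem}

\begin{proof}
For (a), suppose that $\|h\|_{C^1[0,\ell]}\leq\sigma$ on $[0,t]$, where $\sigma$ is small. By interpolation on $[0,\ell]$, we have $\|h\|_{L^2}^4\leq C\sigma^2\|\phi\|_{L^2}^2$. Then \eqref{expansion} gives
\[
G(v,\ell)\geq\tfrac12\mu\ell^3\|\phi\|_{L^2}^2\geq0.
\]
Since $G$ is close to $G_\circ$ in $C^1[0,\ell]$, it follows that $x_H(v)\geq\ell$. Therefore
\[
\|\phi(v)\|_{L^2}^2\leq C(x_H(v)-\ell)\leq C(x_H(0)-\ell),
\]
and the right-hand side tends to zero with $h_0$. For small data, interpolation with the $C^3$ bound improves our assumption to $\|h\|_{C^1[0,\ell]}\leq\sigma/2$. The assumption thus holds for all time. Since $\ell\leq1/r_\infty\leq x_H(0)$ and $h_x$ is bounded, $\phi_*'$ is small on its whole domain. The parameters are nondegenerate because $\mu>0$, so Proposition \ref{isolation} gives $\phi_*=0$.

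For (b), we take $h_0=\lambda\eta_*'$, with $\eta_*$ as in the proof of Proposition \ref{escape}. By \eqref{expansion}, $G(0,\ell)<0$ for small $\lambda\neq0$. Hence $r_\infty\geq1/x_H(0)>r_+$. A final state without hair would have radius $r_+$, so the final state has hair. The lower bound is Proposition \ref{isolation}.

For (c), let $\mathcal{O}\subset\mathcal{D}$ be the set of data with $r_\infty>r_+$. By \eqref{transversal}, this condition is equivalent to having $G(v,x)<0$ for some $v$ and some $x<1/r_+$. Thus $\mathcal{O}$ is open, and all of its final states have hair. Let $\mathcal{D}'\subset\mathcal{D}$ be the open and dense set of data with nondegenerate parameters. By Proposition \ref{escape}, all data in $\mathcal{D}'$ whose final state has no hair lie in $\overline{\mathcal{O}}$. The set $\mathcal{O}\cup(\mathcal{D}'\setminus\overline{\mathcal{O}})$ is therefore open and dense in $\mathcal{D}$, and all of its final states have hair.
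\end{proof}

\begin{remark}\label{finalRemark}
\begin{enumerate}
\item A growing mode implies $\mu<0$. Suppose that $e^{zv}\eta_0$ solves the linearized equation $2\eta_{xv}=-\mathcal{L}\eta$, where $\Re z>0$ and $\eta_0\in X$ is smooth and nonzero. If $\eta_0(\ell)=0$, then Proposition \ref{sideways} with $m=|\eta_x|$ would force decay. So $\eta_0(\ell)\neq0$, and \eqref{linearEnergy} gives $(\Re z)\mathcal{H}[\eta_0]=-|z\eta_0(\ell)|^2<0$. In particular, Theorem \ref{hairTheorem} covers the instabilities found in \cite{Zheng1} for conformal mass and Dirichlet conditions, including the near-extremal one with $q=0$.

\item The substitution $\eta=\chi\exp\left(iq\QQ\int_0^x(\ell-y)G_\circ^{-1}\,dy\right)$ gives
\[
\mathcal{H}[\eta]=\int_0^\ell\left[G_\circ|\chi_x|^2+\left(V_\circ-\frac{q^2\QQ^2(\ell-x)^2}{G_\circ}\right)|\chi|^2\right]dx.
\]
Hence every subextremal RN-AdS black hole with $\QQ\neq0$ has $\mu<0$ when $|q|$ is large.

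\item Let $r_+\to0$ with $\QQ=\Phi r_+$, where $|\Phi|<1$ is fixed. For $\chi\in C_c^\infty(0,\infty)$ and $x=\tan s$, the form above tends to $\int_0^{\pi/2}(|\chi_s|^2-q^2\Phi^2|\chi|^2)\,ds$. Small black holes therefore have $\mu<0$ when $|q\Phi|>2$. This is the superradiance condition for the lowest mode of anti-de Sitter space.
\end{enumerate}
\end{remark}

\section{Conclusion}\label{conclusion}

We have proved that spherically symmetric solutions of \eqref{EMKG} satisfying \eqref{admissible} settle down to a stationary black hole, and that this black hole generically has hair when RN-AdS is linearly unstable. The result holds at any distance from the threshold of instability, and it requires no prior construction of the hairy solutions.

Several questions remain. There may be more than one hairy black hole with given mass and charge, and we have not shown that generic solutions select the one of greatest area. Our argument also does not decide what happens if the horizon radius $r$ never grows enough to satisfy $M<r+2r^3$, in which case the limit might be extremal. Finally, it would be interesting to extend Proposition \ref{keyProposition} to other scalar masses, and in particular to the massless field simulated in \cite{BGL}.

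\end{document}
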